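\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\def\ra{\rightarrow}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cX{{\mathcal X}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bN{{\mathbb N}}
\def\bC{{\mathbb C}}
\def\bL{{\mathbb L}}
\def\sA{{\mathsf A}}
\def\CH{\mathrm{CH}}
\def\Gr{\mathrm{Gr}}
\def\Tor{\mathrm{Tor}}
\def\Hom{\mathrm{Hom}}
\def\codim{\operatorname{codim}}

\title[Torsion orders]{On torsion orders of very general Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} led Hassett and Tschinkel \cite{HT} to prove that a very general non-rational Fano threefold is not stably rational, unless perhaps it is birational to a cubic. Engel, de Gaay Fortman and Schreieder \cite{EGFS} removed the exception. In each case one shows that the diagonal has no integral decomposition. This failure is measured by the \emph{torsion order} $\Tor(X)$, the least $N>0$ such that $N(\Delta_X-X\times o)$, with $o$ a point, is rationally equivalent to a cycle supported over a divisor of the first factor. It is a stable birational invariant, and the results above say that $\Tor(X)>1$. We compute it for all but two of the $105$ families.

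\begin{theo}\label{theo:main}
Let $X$ be a very general member of a family of smooth Fano threefolds over $\bC$, other than the sextic double solids and the quartics. Then $\Tor(X)$ equals
\begin{itemize}
\item $60$, if $X$ is a double Veronese cone or a blowup of one;
\item $12$, if $X$ is an intersection of a quadric and a cubic in $\bP^5$;
\item $6$, if $X$ is a Gushel--Mukai threefold, a quartic double solid, or a blowup of the latter;
\item $2$, for the remaining non-rational families.
\end{itemize}
\end{theo}

The first two cases are the principal ones. The torsion order divides the degree of any unirational parametrization. So if a very general double Veronese cone is unirational, every parametrization has degree divisible by $60$. Also, no threefold in the first three cases is stably birational to a conic bundle over a rational variety of any dimension. We do not determine the torsion orders of the two excluded families.

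Torsion orders were studied by Chatzistamatiou--Levine \cite{CL} and Schreieder \cite{Sch}. Together with \cite{HT}, the results of \cite{CL} leave the possibilities $6$ and $12$ in the second case. The words `very general' cannot be dropped, since some smooth cubic threefolds are stably rational \cite{TZ}. For refinements of \cite{HT} in another direction, see \cite{Voisin26}.

We degenerate to a \emph{rational} threefold with many nodes, smooth the nodes independently, and find an obstruction in the relations among the vanishing cycles. This idea is due to \cite{EGFS}, who treat curves on abelian varieties and regular matroids. Our configurations are not regular, and we need prime powers, so we work directly with a decomposition of the diagonal. It produces a vector field on a torus, an analogue of the `solutions in Albanese graphs' of \cite{EGFS}. For configurations attached to $\mathsf E_7$, this field must be proportional to the logarithm up to order $5$, $4$ or $3$. The denominators of the logarithm then give $60$, $12$ and $6$.

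The main difficulty is that the decomposition exists only after an unknown finite base change. We handle this with perverse estimates on an absolute integral closure, in the spirit of Bhatt \cite{Bhatt}. The theorems of \cite{EGFS} are used only for threefolds birational to a cubic.

\section{Organization of the cases}\label{sect:org}

The following families have non-rational general member \cite{IP}, \cite[\S2]{HT}. Here $d=-K_X^3$.
\begin{itemize}
\item Rank one, index one: $d=2,4,6,8,10,14$. The case $d=10$ is that of Gushel--Mukai threefolds.
\item Rank one, index two: double Veronese cones, quartic double solids and cubics, with $d=8,16,24$.
\item Blowups of these three along an elliptic curve ($d=4,8,12$), and of a cubic along a line ($d=18$).
\item Four families of conic bundles over rational surfaces, with $d=6,12,14,12$.
\end{itemize}

We use the following facts about smooth projective rationally connected varieties.
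\begin{enumerate}
\item[(T1)] $\Tor(X)$ is the order of $P-o$ in $\CH_0(X_F)$, where $F=\bC(X)$ and $P$ is the generic point. The very general and the geometric generic fiber of a family have the same torsion order \cite[\S1]{CL}.
\item[(T2)] Suppose a flat projective family over a smooth curve has an integral fiber with a universally $\CH_0$-trivial resolution $Y$. Then $\Tor(Y)$ divides the torsion order of the very general fiber \cite{CTP}, \cite[\S3]{CL}.
\item[(T3)] (Roitman) Over any field, the torsion order of a Fano complete intersection of multidegree $(d_1,\dots,d_r)$ divides $\prod d_i!$ \cite[\S4]{CL}.
\item[(T4)] If $X$ is fibered over a rational variety $S$ in conics, resp.\ cubic surfaces, then $\Tor(X)$ divides $2$, resp.\ $6$.
\end{enumerate}
For (T4), note that by (T3) the cycle $2P$, resp.\ $6P$, is equivalent to the fiber of a fixed multisection over a point of $S(F)$, and that $\CH_0(S_F)=\bZ$.

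\begin{lemm}\label{lemm:weak}
Let $Y$ be a smooth projective threefold such that $-K_Y$ is big, base point free, and trivial on only finitely many curves. Then $\Tor(Y)$ divides the torsion order of a smooth Fano threefold of degree $-K_Y^3$.
\end{lemm}
\begin{proof}
The anticanonical model is a Fano threefold with terminal Gorenstein singularities, hence is smoothable \cite{Nam}. The fibers of its small resolution $Y$ are points or trees of rational curves. Apply (T2).
\end{proof}

\section{Nodal degenerations and vector fields}\label{sect:fields}

Let $\varphi:\cX\ra B$ be a flat projective family of threefolds over a smooth affine complex variety. Assume that the geometric generic fiber $X$ is smooth and rationally connected, and put $N=\Tor(X)$. Assume that the singularities of a fiber $X_0$ are nodes, indexed by a set $S$, which are \emph{smoothed independently}. This means that near the node $s$ the family is $xy-zw=t_s$, where the $t_s$ are part of a coordinate system at $0$. We freely replace $B$ by \'etale neighborhoods of $0$. Write $H_s=\{t_s=0\}$ and $H_I=\bigcap_{s\in I}H_s$.

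Let $\delta_s$ be the vanishing cycles, and let $V\subset\bQ^S$ be the space of relations among them. The coordinates restrict to linear forms $z_s$ on $V$, which we call the \emph{configuration} of $X_0$. Put
$$U=\{u\in\bZ^S:\textstyle\sum u_sz_s=0\}.$$
The vectors $(\alpha(\delta_s))_s$, for $\alpha\in H^3(X,\bZ)$, form a subgroup of finite index in $U$.

A \emph{field} is a polynomial map $\theta:V\ra V$, with components $\theta_s=z_s\circ\theta$. It is \emph{radial} if $\theta_s=fz_s$ for all $s$, with $f$ a polynomial. For $Q\subset S$ put $V_Q=\{z_s=0,\ s\in Q\}$. We say $\theta$ is \emph{tangent to $Q$} if $\theta(V_Q)\subset V_Q$.

Fix $m\ge1$ and set
$$R=\bZ[h_s:s\in S]/(\text{monomials of degree}>m).$$
Let $u\in U$ act on $R$-modules by $\prod(1+h_s)^{u_s}$, and write $\overline M$ for the coinvariants of $M$. Setting $1+h_s=\exp(z_s)$ identifies $\overline R\otimes\bQ$ with the polynomials on $V$ modulo degree $>m$. The ideal $(h_s)_{s\in Q}$ becomes the ideal of $V_Q$.

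\subsection{Coefficient sheaves}
Fix $\Lambda=\bZ/p^n$; flat and injective $\Lambda$-modules are the same. Let $B^+$ be the normalization of $B$ in an algebraic closure of $\bC(B)$. Its local rings are strictly henselian. For $x\in B^+$, let $\codim x$ be the codimension of its image in $B$, and put
$$Q(x)=\{s: x\notin H_s\}.$$
The sheaf $x_*E$ is injective for every flat $\Lambda$-module $E$. Taking $x$ generic shows that the constant sheaf $\Lambda$ is injective.

We say that a sheaf $F$ of $\Lambda$-modules on $B^+$ has \emph{defect} $\le c$ if $\cH^i_Z(F)=0$ for all closed $Z\subset B$ and all $i<\codim Z-c$. In that case a germ of $F$ is zero as soon as it vanishes at all generizations of codimension $\le c$.

\begin{lemm}\label{lemm:defect}
If $F$ is flat of defect $\le c$, then $F|_{H_s}$ has defect $\le c+1$.
\end{lemm}
\begin{proof}
We may replace $F$ by $F[p]$. Indeed, $F[p]$ has a right resolution by copies of $F$, and $F$ is an iterated extension of copies of $F[p]$. We may also push forward along the integral morphism $B^+\ra B$.

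If $F$ is constructible, the hypothesis says that $F[\dim B-c]\in{}^pD^{\ge0}$. The inclusion $j$ of $B\setminus H_s$ is affine, so $j_!j^*$ is perverse $t$-exact \cite[4.1.3]{BBD}. Conclude using $j_!j^*F\ra F\ra F|_{H_s}$. This argument also applies to constructible complexes.

In general, $F$ is a filtered union of constructible sheaves $F'$. The hypothesis and the support conditions give
$$\Hom\big({}^p\tau_{<0}(F'[\dim B-c]),\,F[\dim B-c]\big)=0.$$
So $F'\ra F$ factors through a constructible complex to which the previous case applies. Finally, $\cH^i_Z$ commutes with filtered colimits.
\end{proof}

Let $\cO$ be the quotient of the constant sheaf $R\otimes\Lambda$ with stalks
$$\cO_x=(R\otimes\Lambda)/(h_s)_{s\in Q(x)}.$$
It is $\bN^S$-graded, and a component whose degree has support $I$ is $\Lambda_{H_I}$. We regard subsets of $S$ as degrees. All graded modules are truncated above total degree $m$.

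We construct graded $\cO$-modules $\cO=L_0\subset L_1\subset\dots\subset L_m=L$ with
\begin{equation}\label{eq:gr}
L_a/L_{a-1}=\bigoplus_{|I|=a}\cO\otimes_\Lambda F_I,
\end{equation}
where $F_I$ is a flat sheaf supported on $H_I$, of defect $\le2|I|$, placed in degree $I$. We start with $F_\emptyset=\Lambda$.

For $|I|=a\geq 1$, let $M^I$ be the component of $L_{a-1}$ of degree $I$. It is an iterated extension of the sheaves $F_J|_{H_I}$ with $J\subsetneq I$. By Lemma~\ref{lemm:defect} these have defect $\le a+|J|\le 2a-1$. So $M^I$ embeds in
$$L^I=\prod_{\codim x\le 2a-1}x_*(M^I_x).$$
This sheaf is injective, flat, and of defect $\le 2a-1$. Hence $F_I=L^I/M^I$ is flat of defect $\le2a$. Define $L_a$ as the pushout of $L_{a-1}$ along the maps $\cO\otimes M^I\ra\cO\otimes L^I$.

By \eqref{eq:gr}, a component of $L$ whose degree has support $I$ is isomorphic to $L^I$, where $L^\emptyset=\Lambda$. So \emph{every graded component of $L$ is injective}. On stalks the maps $L^I_x\ra F_{I,x}$ have sections. So \emph{the filtration of $L_x$ splits over $\cO_x$}.

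\begin{lemm}\label{lemm:extend}
Let $x\in H_I$ have codimension $2|I|$. Suppose $g\in L^I_x$ lies in $M^I_\beta$ for each proper generization $\beta\in H_I$ of $x$. For $r\in I$ let $\epsilon_r(\beta)\in F_{I\setminus r,\beta}$ be its image. Suppose that, for each $r$, the $\epsilon_r(\beta)$ all come from one element of $F_{I\setminus r,x}$. Then $g\in M^I_x$.
\end{lemm}
\begin{proof}
The kernel of $M^I\ra\bigoplus_rF_{I\setminus r}|_{H_I}$ has defect $\le2|I|-2$. So this map is injective on $H^1_x$. Thus the restriction of $g$ to the punctured local scheme extends to a germ of $M^I$. That germ equals $g$, since $H^0_x(L^I)=0$.
\end{proof}

\subsection{The field attached to a decomposition}
Choose a point $0\in B^+$ over $0$, and let $\Sigma$ be its local scheme. It is integral over the strict henselization of $B$. Write $P$ and $P_a$ for the stalks of $L$ and $L_a$ at $0$.

\begin{prop}\label{prop:field}
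After shrinking $B$, there are elements $G_s\in\overline P$ such that, for all $\alpha\in H^3(X,\bZ)$:
\begin{enumerate}
\item[(a)] $\sum_s\alpha(\delta_s)G_s=0$;
\item[(b)] $G_s$ maps to zero in $\overline{L_y}$ whenever $y\in\Sigma$ and $s\in Q(y)$;
\item[(c)] $\alpha(\delta_s)(G_s-Nh_s)=0$ modulo terms of degree $\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a family of surfaces.}
The decomposition of $N\Delta_X$ gives a smooth projective surface $D$, possibly disconnected, a morphism $j:D\ra X$, and $\Gamma\in\CH^2(D\times X)$, such that $\Gamma_*j^*=N$ on $H^3(X)$. Subtracting products of components of $D$ with curves, we may assume that the fibers of $\Gamma$ over $D$ are homologically trivial.

Spread these data out over a finite normal cover $B'\ra B$. We get a smooth $\cD_1$, projective over $B'$, a morphism $j:\cD_1\ra\cX$, and a cycle $\Gamma$ on $\cD_1\times_B\cX$. We may assume that $\prod t_s=0$ has simple normal crossings on $\cD_1$.

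Work over a small ball around $0$. Integrating $[\Gamma]$ over the vanishing spheres at the node $s$ gives a class $\eta_s\in H^1(\cD_1\setminus\{t_s=0\},\bZ)$. On the locus of smooth fibers, $\eta_s$ is the pairing of $\delta_s$ with the class of $\Gamma$ in $H^1(R^3\varphi_*\bQ)$. So $\eta=(\eta_s)$ takes values in $U$. Up to an overall sign,
\begin{equation}\label{eq:eta}
\int_Dj^*\alpha\cup\eta_s=N\alpha(\delta_s).
\end{equation}

\emph{The class $\eta_s$ extends to $\cD_1$ and vanishes on each component $E$ of $\{t_s=0\}$.} To see this, let $E^\circ$ be the complement in $E$ of the other components. Along the node $s$ over $E^\circ$, the space $\cD_1\times_B\cX$ has local equation $xy-zw=u^d$. It is thus a rational homology manifold there, and $[\Gamma]$ is a rational cohomology class. Take a tubular neighborhood of $E^\circ$. The vanishing spheres over it, together with the nodes over $E^\circ$, retract onto $E^\circ$. Hence $[\Gamma]$ is a pullback on the sphere bundle, and $\eta_s$ vanishes on the punctured neighborhood. This proves the claim, as $H^1(E)\ra H^1(E^\circ)$ is injective.

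Choose a projective birational $B''\ra B'$ such that the strict transform $f:\cD\ra B''$ is flat. Let $\tau:B''\ra B$ be the projection. Let $\bL$ be the rank one local system of $R\otimes\Lambda$-modules on $\cD$ with monodromy $\prod(1+h_s)^{\eta_s}$. For a complex $C$ of $R$-modules put $C_U=C\otimes^L_{\bZ[U]}\bZ$; this is computed by a finite Koszul complex. Since $\bL$ is induced from a $U$-torsor, there is a natural morphism $\Lambda\ra\bL_U$.

By the comparison theorem and proper base change, these data with finite coefficients exist over an \'etale neighborhood of $0$. We replace $B$ by that neighborhood.

\emph{Step 2: a twisted trace.}
Put $\cP=R^4f_*(\bL\otimes_R\cO)$. By Step 1, $\bL\otimes\cO_b$ is trivial on each irreducible component of each geometric fiber $\cD_b$. So the stalks of $\cP$ are free over those of $\cO$. Let $K$ be the pullback of $R\tau_*\cP$ to $B^+$. By the projection formula, $K\otimes^L_\cO\Lambda$ has no cohomology in negative degrees. Therefore, for every injective $\Lambda$-sheaf $E$,
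$$\Hom_{\cO}(K,E[1])=\Hom_\Lambda(K\otimes^L_\cO\Lambda,E[1])=0.$$
Integration over $D$ at the generic point of $B^+$ defines $K\ra\Lambda$. The vanishing above lets us lift it, one degree at a time, to an $\cO$-linear morphism $K\ra L$. Composing $j^*$, the morphism $\Lambda\ra\bL_U$, and this lift, we obtain
$$\Theta:R\varphi_*\Lambda[4]\ra K_U\ra L_U.$$

\emph{Step 3: vanishing cycles.}
Let $C$ be the constant complex $R\Gamma(X,\Lambda)$ on $\Sigma$. The vanishing cycles of the nodes give a triangle
$$\bigoplus_s\Lambda_{H_s}[-4]\ra R\varphi_*\Lambda\ra C,$$
whose connecting map sends $\alpha$ to $(\alpha(\delta_s))_s$. Composing with $\Theta$ gives morphisms $\Lambda_{H_s}\ra L_U$. Let $G_s\in H^0(P_U)=\overline P$ be the image of $1$. Properties (a) and (b) follow at once.

For (c), truncate $L$ to $L'=\Lambda\oplus\bigoplus_sL^{\{s\}}$. Its components are injective, and $L^{\{r\}}$ has defect $\le1$. So $R\underline\Gamma_{H_s}L'=L^{\{s\}}$. Thus $G_s$, modulo degree $2$, lifts canonically to an element $G'_s$ of the stalk $L^{\{s\}}_0$.

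Put $H=\bigcup H_s$, and compare via $\Theta$ the long exact sequences of cohomology with supports in $H$. The class $\alpha\in H^3(\Sigma\setminus H,R\varphi_*\Lambda)$ has boundary $(\alpha(\delta_s))_s$. Its image in $H^{-1}(\Sigma\setminus H,L'_U)=U\otimes\Lambda$ is $\pm\int_Dj^*\alpha\cup\eta$. The boundary of $u\in U$ is $\pm\sum u_sh_s$. Now \eqref{eq:eta} gives
$$\sum_s\alpha(\delta_s)G'_s=\pm N\sum_s\alpha(\delta_s)h_s\quad\text{in }\bigoplus_sL^{\{s\}}_0.$$
After changing the sign of $G$ if necessary, this is (c).
\end{proof}

\section{Configurations of $28$, $27$ and $16$ nodes}\label{sect:config}

Let $V=\{z\in\bQ^8:\sum z_i=0\}$. Let $\sA_{28}$ consist of the forms $z_i+z_j$, indexed by the edges $ij$ of the complete graph. Let $\sA_{27}$ be obtained by omitting one form.

Up to sign, these forms are the minuscule weights of $\mathsf E_7$. They satisfy $z_s\cdot z_s=3/2$ and $z_s\cdot z_r=\pm1/2$. The Weyl group is doubly transitive on them, and has two orbits on triples. Any three forms are independent. The dependent quadruples are called \emph{tetrads}; a triple lies in at most one.

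For a root $\alpha$ there is an orthonormal basis $e_1,\dots,e_6$ of $\alpha^\perp$ in which the forms are
\begin{equation}\label{eq:root}
\tfrac12\alpha\pm e_i\quad(12\text{ forms}),\qquad \tfrac12\textstyle\sum\pm e_i\quad(16\text{ forms}).
\end{equation}
The last sixteen form a configuration $\sA_{16}$ on $V/\alpha$. It can also be written as
$$a_i-b_j\quad(1\le i,j\le4),\qquad \textstyle\sum a_i=\sum b_j=0.$$
A \emph{trope} $C$ is the union of a row and a column of this array, with their common entry removed. It is the support of a vector $w_C$. Each pair of entries lies in exactly two tropes, and is their intersection. The six forms of a trope are a basis.

\subsection{Geometric realization}\label{subsect:real}
Blow up seven general points of $\bP^3$. The anticanonical model is a double Veronese cone with $28$ nodes. These are the images of the $21$ lines through two of the points and the $7$ twisted cubics through six. With six points one gets a quartic double solid with $16$ nodes \cite{DO,Pro}.

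The relations among vanishing cycles are given by the degrees of divisors on the exceptional curves of a small resolution \cite{Cle}. Let $l$ be the class of a line, and $l_i$ that of a line in the $i$th exceptional plane. Put $z_i=\frac12l-l_i$ for $i\le7$. The contracted curves then have classes $z_i+z_j$ and $-(z_i+z_8)$. So the configurations are $\sA_{28}$ and $\sA_{16}$.

The nodes of a Fano threefold can be smoothed independently \cite{Fri,Nam}. We get families as in Section~\ref{sect:fields}, whose general fibers are double Veronese cones and quartic double solids. Restrict the first family to one divisor $H_s$, and blow up the persisting node. This gives a family with configuration $\sA_{27}$. Its general fiber is the blowup of a one-nodal double Veronese cone at the node.

\subsection{Tangent fields}
\begin{lemm}\label{lemm:log}
A field tangent to every hyperplane of $\sA_{28}$, resp.\ $\sA_{16}$, and of degree at most $5$, resp.\ $3$, is radial.
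\end{lemm}
\begin{proof}
For $\sA_{28}$, write the field as $(g_1,\dots,g_8)$ with $\sum g_i=0$. On $z_i=z_j$, the polynomial $g_i-g_j$ vanishes along the six hyperplanes $z_i+z_k=0$, so it is zero. Thus $g_i\equiv\pm g_j$ modulo $z_i\mp z_j$. On $z_i=0$, the polynomial $g_i$ then vanishes along seven hyperplanes, so $z_i$ divides $g_i$. Newton interpolation gives
$$g_i=f_0z_i+f_1z_i^3+f_2z_i^5,$$
with polynomials $f_k$ independent of $i$, and $f_2$ constant. Sum over $i$. At $(1,5,-7,-8,9,0,0,0)$ the cubes sum to zero and the fifth powers do not. Hence $f_2=0$, and then $f_1=0$.

For $\sA_{16}$, the same argument with four hyperplanes shows that the field is tangent to $a_i=a_j$ and to $b_i=b_j$. So its component along each of the eight coordinates $c$ is $f_0+f_1c+f_2c^2+f_3c^3$, with $f_3$ constant. Moreover
$$f_2\textstyle\sum(a_i^2-b_i^2)+f_3\sum(a_i^3-b_i^3)=0.$$
Taking $b=-a$ gives $f_3=0$. Then $f_2=f_0=0$.
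\end{proof}

Expanding in powers of the linear form $\alpha$, we deduce:
\begin{equation}\label{eq:sixteen}
\parbox{0.85\textwidth}{a field of degree $\le3$ on $V$, tangent to the last sixteen hyperplanes in \eqref{eq:root}, is the sum of a radial field and a field $v\mapsto q(v)\alpha$.}
\end{equation}

We need a version of Lemma~\ref{lemm:log} with weaker hypotheses. Call $\theta$ \emph{$(I,e)$-tangent} if every subset of $S\setminus I$ with more than $e$ elements contains a nonempty set to which $\theta$ is tangent. For a root $\alpha$ put $\rho_\alpha(v)=(\alpha\cdot v)\alpha$.

\begin{prop}\label{prop:rigid}
Consider $\sA_{28}$ with $m=5$, or $\sA_{16}$ with $m=3$. Let $\theta$ be a homogeneous $(I,e)$-tangent field of degree $\le m-|I|$, with $e\le|I|$. Then $\theta$ is radial, with the following exceptions.
\begin{enumerate}
\item For $\sA_{28}$: $e=4$, $I=\{\frac12\alpha\pm e_5,\frac12\alpha\pm e_6\}$ for a root $\alpha$, and $\theta$ is a radial field plus a multiple of $\rho_\alpha$.
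\item For $\sA_{16}$: $e=|I|=3$, and $\theta$ is a constant multiple of $w_C$ for a trope $C\supset I$.
\end{enumerate}
\end{prop}
\begin{proof}
A constant $\theta$ has at most $|I|+e$ nonzero components. For $\sA_{28}$, the edges vanishing on a nonzero vector form a disjoint union of complete bipartite graphs and a clique on at most six vertices. There are at most $16$ of them, so $\theta=0$. For $\sA_{16}$, a nonzero vector satisfies at most ten equalities $a_i=b_j$, and exactly ten only if it is proportional to some $w_C$. So we may assume $\deg\theta\ge1$.

Let $T\subset S\setminus I$ be maximal among the sets containing no nonempty set to which $\theta$ is tangent. Then $|T|\le e$, and
\begin{equation}\label{eq:T}
\theta_s\text{ vanishes on }V_{T\cup s}\text{ for all }s\notin I\cup T.
\end{equation}
If $T=\emptyset$, apply Lemma~\ref{lemm:log} to $\theta\prod_{s\in I}z_s$.

If $1\le|T|\le3$, we deduce from \eqref{eq:T} that $\theta$ is tangent to $T$, a contradiction. We may multiply $\theta$ by a form $z_s$, $s\in I$, which is nonzero on $V_T$, and remove $s$ from $I$. So we may assume $|I|=|T|$.

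\emph{Case $|T|\le2$.} Fix $r\in T$. The other forms of $\sA_{28}$ correspond to the $27$ lines on a cubic surface, and the tetrads through $r$ to the tritangent planes. For $\sA_{16}$ we get the $15$ lines complementary to a double six. In both cases each line lies on $m$ planes. It is skew to $16$, resp.\ $8$, other lines. Two lines have at most $m$ common transversals.

By \eqref{eq:T}, $\theta_r$ vanishes on $V_{T\cup\Pi}$ for each plane $\Pi$ containing no line of $I\cup T$. Choose a line $s\notin I\cup T$ which is skew to $T\setminus r$ and meets fewer than $|I|$ lines of $I$. There are at least $9$, resp.\ $3$, choices. Each lies on at least $m-|I|+1>\deg\theta$ such planes $\Pi$.

On $V_{\{r,s\}}$ the planes through $s$ cut out coordinate hyperplanes of the $\mathsf D_5$ root space, and the lines skew to $s$ give half-spin weights. So our planes cut distinct hyperplanes on $V_{T\cup s}$, and $\theta_r$ vanishes on $V_{T\cup s}$. For the same reason, different choices of $s$ cut distinct hyperplanes on $V_T$. Hence $\theta_r=0$ on $V_T$. This finishes $\sA_{16}$.

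\emph{Case $T=\{34,56,78\}$.} Here $\deg\theta\le2$. On $V_T$ write $z_{2i-1}=-z_{2i}=a_i$ and $g_{2i-1},g_{2i}=p_i\pm v_i$, so that $\sum p_i=0$. We must show that the $p_i$ vanish.

Each hyperplane $a_i=\pm a_j$ comes from two edges. If neither is in $I$, then $p_i+p_j$ vanishes on it and $v$ is tangent to it. The twelve hyperplanes form three classes of four, according to the partition $ij|kl$. Note that $p_i+p_j=-(p_k+p_l)$. This polynomial is zero if its class has at most one edge in $I$, which holds for at least two classes.

If $12\notin I$, then $p_1=0$ by \eqref{eq:T}, and we are done. Otherwise we may assume that the other two edges of $I$ lie in one class $ij|kl$. Then $v$ is tangent to all hyperplanes of the other classes. At least three hyperplanes of the class $ij|kl$ have an edge outside $I$. On such a hyperplane, say $a_i=a_j$, we have $p_i+p_j=\pm(v_i-v_j)$. This vanishes along $a_i=\pm a_k$ and $a_i=\pm a_l$, hence on the whole hyperplane. So $p_i+p_j=0$.

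\emph{Case $T=\{67,68,78\}$.} Now $V_T=\{z_6=z_7=z_8=0\}$, and we must show that $g_6,g_7,g_8$ vanish on it. For $i\le5<k$ with $ik\notin I$, we have $g_k=-g_i$ on $z_i=0$. Say that, among the vertices $6,7,8$, the last lies on the most edges of $I$. Then $g_6=g_7=:q$. Also $g_8=q$, unless all three edges of $I$ contain $8$.

The plane $z_i=0$ of $\bP(V_T)$ contains four lines $z_j=0$ and three lines $z_j+z_k=0$. When the relevant edges are outside $I$, the quadric $q$ vanishes on the former and $q+g_8$ on the latter. If all edges of $I$ contain $8$, all these conditions hold, and $q=g_8=0$. Otherwise $g_8=q$. For at least four values of $i$, some edge $ik$ with $k>5$ is outside $I$. In these planes each edge of $I$ spoils at most one of the seven lines. So $q=0$.

\emph{Case $|T|=4$.} Here $|I|=4$, and $\theta$ is linear with transpose $\theta^*$. Since $\theta$ is not tangent to $T$, there is a surjection $\pi=(y_1,y_2,y_3):V^*\ra\bQ^3$ killing the $z_r$, $r\in T$, such that $\psi=\pi\theta^*$ does not kill them all. The $2\times2$ minors $m_{ij}$ of $(\pi,\psi)$ are quadrics of rank $\le4$, not all zero. By \eqref{eq:T} they vanish at $z_s$ for all $s\notin I$. They satisfy
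\begin{equation}\label{eq:syz}
y_1m_{23}+y_2m_{31}+y_3m_{12}=0.
\end{equation}
Choose the $y_i$ so that the nonzero minors are linearly independent.

The quadric $q_s(v)=6(z_s\cdot v)^2-v\cdot v$ vanishes at every $z_r$ except $z_s$. So the $q_s$ are a basis of all quadrics, and each minor has the form $\sum_{s\in I}c_sq_s$.

We claim that $c=\sum c_s$ is zero. Otherwise the operator $\sum6c_sz_s\otimes z_s$, of trace $9c$, has the eigenvalue $c$ with multiplicity at least three. It must then have rank four. So the matrix $(z_s\cdot z_r)-\operatorname{diag}(c/6c_s)$ has rank one. Its off-diagonal entries are $\pm\frac12$, so its diagonal entries are all $\frac12$ or all $-\frac12$. Then the $c_s$ all equal $c/6$, or all equal $c/12$, which is absurd.

Independent diagonal quadrics form a regular sequence. So \eqref{eq:syz} forces $I$ to be a tetrad. Its forms are $\frac12(\pm\alpha_1\pm\alpha_2\pm\alpha_3)$ for orthogonal roots $\alpha_i$. The minors lie in the span of $x_1x_2,x_1x_3,x_2x_3$, where $x_i(v)=\alpha_i\cdot v$. No $z_s$ is killed by all three $x_i$.

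If all three minors were nonzero, \eqref{eq:syz} would make the $y_i$ span the $x_i$. This is impossible, as $\pi$ kills $T$. So we may assume that $m_{23}=0$, and the other two have a common factor, say $x_1$. Then $\langle y_2,y_3\rangle=\langle x_2,x_3\rangle$, and $\psi=b\pi+(b'x_1,0,0)$ with $b'\neq0$.

For $r\in T$, the vector $\psi(z_r)$ is thus a nonzero multiple of $(1,0,0)$. If $x_1(z_s)=0$, then $\pi(z_s)$ is not such a multiple. So the only nonempty subset of $T\cup s$ to which $\theta$ can be tangent is $\{s\}$. By \eqref{eq:sixteen}, $\theta$ is radial plus $q(v)\alpha$, where $\alpha=\alpha_1$.

Use the notation \eqref{eq:root}, with $I$ as in (1). Omit one pair from the eight forms $\frac12\alpha\pm e_i$, $i\le4$. The other six contain a nonempty set to which $\theta$ is tangent, so $q$ lies in their span. Intersecting these four spans shows that $q$ is proportional to $\alpha$.
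\end{proof}

\section{Lower bounds for the torsion order}

\begin{theo}\label{theo:lower}
In the setting of Section~\ref{sect:fields}, suppose the configuration is $\sA_{28}$, $\sA_{27}$ or $\sA_{16}$. Then $N$ is divisible by $60$, $12$ or $6$, respectively.
\end{theo}

\begin{proof}
Take $m=5,4,3$, respectively. Fix a prime $p$, take $n$ large, and let $G=(G_s)$ be given by Proposition~\ref{prop:field}.

A \emph{constant} will mean a nonzero integer independent of $n$. If a complex $A_0\ra A_1\ra A_2$ of finitely generated abelian groups is exact over $\bQ$, then a constant multiple of the identity of $A_1$ is null-homotopic. So a description of the rational solutions of a linear system applies to its solutions with coefficients in any $\Lambda$-module, after multiplication by a constant. Only finitely many systems occur below. In Steps 1--3 we multiply by constants without further mention.

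Put $\ell=(m!\log(1+h_s))_s$. For $f\in\overline P$, the tuple $f\ell$ satisfies (a) and (b). \emph{We claim that a constant multiple of $G$ has this form.} By descending induction, it suffices to show the following. If $G$ satisfies (a) and (b) and has entries in $\overline{P_a}$, then some $G-f\ell$ has entries in $\overline{P_{a-1}}$. Here $P_{-1}=0$.

\emph{Step 1: the general case.}
For $x\in\Sigma$ let $\cQ_x$ be the collection of the sets $Q(y)$, where $y\in\Sigma$ is a specialization of $x$. If $x\in H_I$, then
\begin{equation}\label{eq:Krull}
\parbox{0.85\textwidth}{every $A\subset S\setminus I$ with $|A|>\codim x-|I|$ contains a nonempty member of $\cQ_x$.}
\end{equation}
Indeed, intersect the closure of $x$ with the $H_s$ for $s\notin A\cup I$. By Krull's theorem the result has codimension $<|S|$, so it is not contained in $H_S$.

For $|I|=a$, the $F_I$-component of $G$ is a field of degree $\le m-a$ with coefficients in $F_{I,0}$. By (b) and the splitting of the stalks, its image at $x$ is tangent to every member of $\cQ_x$. If $\codim x\le2a$, it is therefore $(I,a)$-tangent.

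Outside the two exceptional cases, Proposition~\ref{prop:rigid} shows that it is radial at all such $x$. Since $F_I$ has defect $\le2a$, it is radial, and we remove it by subtracting some $f\ell$. For $\sA_{27}$, we apply Proposition~\ref{prop:rigid} with the omitted form added to $I$. Then $e<|I|$, so no exception occurs.

\emph{Step 2: the case $\sA_{28}$, $a=4$.}
After removing radial parts,
$$G=G'+\sum_{I,\alpha}\rho_\alpha\, g_{I,\alpha},\qquad g_{I,\alpha}\in L^I_0,$$
where $G'$ has entries in $\overline{P_3}$ and $(I,\alpha)$ runs over the pairs in exception (1). We show that each $g=g_{I,\alpha}$ maps to zero in $F_{I,x}$ whenever $\codim x\le8$.

By Proposition~\ref{prop:rigid}, we may assume that $\codim x=8$ and that $\rho_\alpha$ is tangent to all members of $\cQ_x$. The other $g_{I,\alpha'}$ then lie in $M^I_x$, since $\rho_\alpha+\rho_{\alpha'}$ is not an exception. Also $g$ lies in $M^I_\beta$ for all proper generizations $\beta\in H_I$ of $x$.

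Put $T=\{\frac12\alpha+e_i:i\le4\}$, and let $s$ be one of the last sixteen forms in \eqref{eq:root}. By \eqref{eq:Krull}, $T\cup s$ contains a nonempty member of $\cQ_x$. This member cannot meet $T$, because $\alpha$ is not in the span of $T\cup s$. Hence $\{s\}\in\cQ_x\subset\cQ_\beta$. By \eqref{eq:Krull} again, $T$ contains a nonempty member of $\cQ_\beta$. By \eqref{eq:sixteen}, a quadratic field tangent to all of $\cQ_\beta$ therefore lies in
$$W=\{\text{radial}+q(v)\alpha\ :\ q|_{V_T}=0\}.$$
For $r\in I$, the field $z_r\rho_\alpha$ is not in $W$.

Fix $r\in I$ and put $J=I\setminus r$. For $y$ a specialization of $\beta$, consider the projection $(L_3)_y\ra\cO_y\otimes F_{J,\beta}$. We extend it to the direct summand of $L_y$ generated by $(L_3)_y$ and the $L^{I'}_y$, for all tetrads $I'$. For $I'\ne I$ we extend by zero, which is possible since $J\not\subset I'$. For $I'=I$ we use a fixed retraction $L^I_\beta\ra M^I_\beta$.

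These extensions are compatible as $y$ varies. So the image of $G$ is tangent to all of $\cQ_\beta$. It has the form
$$\theta+z_r\rho_\alpha\,\epsilon_r(\beta),$$
where $\theta$ has coefficients in $F_{J,x}$ and does not depend on $\beta$. Apply to the quadratic part a linear functional that kills $W$ but not $z_r\rho_\alpha$. We find that the $\epsilon_r(\beta)$ come from one element of $F_{J,x}$. By Lemma~\ref{lemm:extend}, $g\in M^I_x$, as required.

\emph{Step 3: the case $\sA_{16}$, $a=3$.}
Now $G=G'+\sum_Iw_Cg_I$, summed over the triples $I$ contained in a trope $C$. Here $G'$ has entries in $\overline{P_2}$, and $g_I\in L^I_0$. If $w_C$ is tangent to $Q(x)$, then $x\in H_C$. So $g_I$ lies in $M^I$ away from $H_C$. We must show that $g_I\in M^I_x$ for $x\in H_C$ of codimension six.

Fix $r\in I$, put $J=I\setminus r$, and let $C'$ be the other trope containing $J$. Let $\theta$ be the linear part of the $F_J$-component of $G'$ at $x$.

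For $s\notin C\cup C'$ we have $\{s\}\in\cQ_x$, by \eqref{eq:Krull} applied to $H_C$. No $g_{I'}$ with $I'\supset J$ contributes to this $G_s$. So $\theta_s$ is a multiple of $z_s$. Up to symmetry these six forms have indices $11,22,12,21,33,44$. Their only relations are
$$z_{11}+z_{22}=z_{12}+z_{21}=-z_{33}-z_{44}.$$
So the six multipliers agree. Hence $\theta$ is radial plus $qw_C+q'w_{C'}$, for linear forms $q,q'$ with coefficients in $F_{J,x}$.

Let $\beta\in H_I$ be a proper generization of $x$. By \eqref{eq:Krull} it has a specialization $y$ with $\emptyset\ne Q(y)\subset C\setminus I$. Apply (b) to some $s\in Q(y)$, noting that $s\notin C'$, and project to $F_{J,\beta}$. We get
$$q+\epsilon_r(\beta)z_r\equiv0\pmod{z_{r'},\ r'\in C\setminus I}.$$
The forms of $C$ are a basis. So $-\epsilon_r(\beta)$ is the coefficient of $z_r$ in $q$, and Lemma~\ref{lemm:extend} applies. This proves the claim.

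\emph{Step 4: denominators.}
Apply an $R$-linear retraction $P\ra R\otimes\Lambda$ to the original $G$. By the claim, the result is congruent to a radial tuple $(fz_s)_s\in\overline R^S$ modulo $p^{n-O(1)}$. Here $f$ has rational coefficients. No $\delta_s$ is rationally trivial, so (c) gives $f(0)\equiv N$ modulo $p^{n-O(1)}$. For large $n$, the numbers $f(0)$ and $N$ thus have the same $p$-adic valuation.

Choose a basis $\lambda_i$ of the lattice generated by the $z_s$, and put $k_i=\exp(\lambda_i)-1$. Then $\overline R$ is the truncated polynomial ring over $\bZ$ in the $k_i$, of which there are at least three. Since $f\lambda_i\in\overline R$, for each $i$ the series
$$f\cdot\Big(1-\frac{k_i}2+\frac{k_i^2}3-\frac{k_i^3}4+\cdots\Big)$$
is integral in degrees $<m$. Let $f_d$ be the part of $f$ of degree $d$ in the $k_i$.

Suppose $p\le m$ and $p\nmid N$. Then $f_0,\dots,f_{p-2}$ are $p$-integral. Comparing $i=1$ and $i=2$ in degree $p-1$ makes $f_0(k_1^{p-1}-k_2^{p-1})/p$ a $p$-integral polynomial, which it is not.

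Suppose $m\ge4$, $p=2$, and $N\equiv2\pmod4$. Degrees $1$ and $2$ show that $f_1/2$ and $f_2$ are $2$-integral. Degree $3$ then gives
$$f_2\equiv k_i^2+k_ik_j+k_j^2\pmod2\qquad\text{for all }i\ne j.$$
This is impossible with three variables.
\end{proof}

\section{Index one Fano threefolds}

From now on $P$ denotes the generic point of $X$, and $F=\bC(X)$.

\subsection{$d=6$: Intersections of a quadric and a cubic}
By (T3), $\Tor(X)$ divides $2!\,3!=12$.

Let $Y$ be a very general fiber of the family with configuration $\sA_{27}$ from \S\ref{subsect:real}. Theorem~\ref{theo:lower} gives $12\mid\Tor(Y)$. We have $-K_Y=2H-E$, where $H^3=1$ and $E$ is the exceptional quadric. So $-K_Y^3=6$.

The anticanonical map is the double cover of the Veronese cone, followed by projection from the image of the node. It is a morphism, finite on $E$. It contracts only curves lying over the ruling through that point. By Lemma~\ref{lemm:weak}, some smooth Fano threefold of degree six has torsion order divisible by $12$. The other families of degree six are rational or conic bundles. So, by (T4), it belongs to our family, and $\Tor(X)=12$ by (T2). This degeneration and the next appear in \cite{KS}.

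\subsection{$d=10$: Gushel--Mukai threefolds}
Here $X$ is a quadric section of a smooth fourfold $W=\Gr(2,5)\cap\bP^7$. The lines of $\Gr(2,5)$ through $P$ are parametrized by the Segre threefold $\bP^1\times\bP^2$. Tangency to $X$ imposes three linear conditions. This gives a zero-cycle of degree three of lines in $W$, each cutting the class $2P$ on $X$.

A blowup of $W$ along a plane is the blowup of $\bP^4$ along a twisted cubic \cite{Todd}. So $\CH_1(W_F)$ is generated by classes defined over $\bC$. Hence $6(P-o)=0$.

Conversely, let $Y$ be the blowup of a very general quartic double solid along a line, with exceptional divisor $E$. In \S\ref{subsect:QDS} we show that $\Tor(Y)=6$. The line is cut out by sections of $2H$. So $-K_Y=2H-E$ is base point free, of degree ten.

A curve on which $-K_Y$ is trivial is negative on $H-E$. It therefore lies in the base curve of the pencil $|H-E|$. So Lemma~\ref{lemm:weak} applies. Only one non-rational family has degree ten, and $\Tor(X)=6$.

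\subsection{$d=8$ and $d=14$}
These threefolds are birational to conic bundles over $\bP^2$, and those of degree $14$ to cubics \cite{IP}. By (T4), $\Tor(X)$ divides $2$. It is not $1$, by \cite{HT} and \cite[Cor.~1.4]{EGFS}.

\section{Fano threefolds of index two}

\subsection{Double Veronese cones}
Theorem~\ref{theo:lower}, applied to the family with $28$ nodes, gives $60\mid\Tor(X)$. For the converse we adapt Roitman's argument.

Write $X\subset\bP(1,1,1,2,3)$ as $w^2=y^3+f_4y+f_6$, and $P=(1,a_1,a_2,y_0,w_0)$. Substitute
$$(1,\ a_1+b_1t,\ a_2+b_2t,\ y_0+y_1t+y_2t^2,\ w_0+w_1t+w_2t^2+w_3t^3)$$
into the equation. Give each coefficient of $t^i$ the weight $i$. The result is $\sum_{i=1}^6\Phi_it^i$, with $\Phi_i$ of weight $i$. Let
$$Z=\{\Phi_1=\dots=\Phi_5=0\}\subset\bP(1,1,1,1,2,2,3)_F.$$

The weight one coordinates do not all vanish at a point of $Z$. Otherwise $\Phi_3=0$ gives $w_3=0$, and $P$ is a flex of the cubic curve over $(1,a_1,a_2)$. So $Z$ lies where $\cO(1)$ is a line bundle, and it carries a zero-cycle of degree $5!/(2\cdot2\cdot3)=10$.

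Nor do $b_1,b_2,y_2,w_3$ all vanish at a point of $Z$. Otherwise $\Phi_6=0$ as well, and the smooth cubic would be rational.

Each point of $Z$ thus defines, over its residue field, a morphism $\bP^1\ra\bP(1,1,1,2,3)$ whose intersection with the Cartier divisor $X$ is $6P$. The Chow groups of this toric variety are generated by classes defined over $\bC$. Hence $60(P-o)=0$, and $\Tor(X)=60$.

\subsection{Quartic double solids}\label{subsect:QDS}
Theorem~\ref{theo:lower}, applied to the family with $16$ nodes, gives $6\mid\Tor(X)$.

Take a line on $X$, lying over a general bitangent of the branch surface. The planes through the bitangent give a pencil of del Pezzo surfaces of degree two. Its generic member contains the line as a $(-1)$-curve. Contracting this curve gives a smooth cubic surface over $\bC(\bP^1)$. By (T4), $\Tor(X)=6$.

\subsection{Cubic threefolds}
Projection from a line and (T4) show that $\Tor(X)$ divides $2$. Equality is \cite[Cor.~1.4]{EGFS}.

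\section{Fano threefolds of higher Picard rank}

A very general member of one of the four families of blowups in Section~\ref{sect:org} is birational to a very general threefold of index two. The torsion orders are therefore $60$, $6$, $2$ and $2$.

The remaining four families are conic bundles over rational surfaces. Their very general members have no integral decomposition of the diagonal \cite{HT}. By (T4), their torsion order is $2$. This completes the proof of Theorem~\ref{theo:main}.

\end{document}
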